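\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sect}[1]{\bigbreak\noindent{\small\bf #1}\ }
\newcommand{\para}[2]{\bigbreak\noindent(#1) {\it #2}\ }
\newcommand{\pf}{\medbreak\noindent{\it Proof.}\ }
\newcommand{\rf}[1]{\medbreak\noindent[#1]\ }

\begin{document}

\centerline{\bf Polynomial Effectiveness of Kohn's Algorithm}
\centerline{\bf for Special Domains}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip.3in\noindent{\small\bf Abstract.} Kohn's algorithm of multipliers is known to terminate effectively for a special domain ${\rm Re}\,z_{n+1}+\sum_j|f_j|^2<0$ of finite type $p$. The general bounds obtained from it for the order of subellipticity are exponentially small in a power of $p$. We prove that the algorithm, restricted to square roots, terminates after $O_n(\log p)$ rounds and therefore yields the order $p^{-O_n(1)}$. The holomorphic functions $f_j$ may depend on all the variables, and forms of every degree are allowed. For $n\geq2$ the logarithmic number of rounds is optimal, even if roots of any prescribed order are admitted. The new tool is a construction by Wronskians of an ideal whose vanishing orders along the fibers of a projection are uniformly comparable to its multiplicities.

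\bigbreak\noindent AMS Subject Classification: 32T25, 32T27, 35N15, 13H15, 14F18.

\bigbreak\noindent Keywords: finite type, subelliptic multipliers, effective Kohn algorithm, fiberwise differentiation, Wronskians, multiplier ideals.

\vskip.2in\sect{\S1. Introduction.} Let $\Omega=\{r<0\}$ be a domain in $\C^{n+1}$ which is smooth and pseudoconvex near the boundary point $0$, with $dr(0)\neq0$. A smooth function germ $g$ at $0$ is a {\it multiplier of order $\varepsilon$} for $(0,q)$-forms if
$$
|||g\varphi|||_\varepsilon^2\lesssim\|\bar\partial\varphi\|^2+\|\bar\partial^*\varphi\|^2+\|\varphi\|^2
$$
for all smooth $(0,q)$-forms $\varphi$ in the domain of $\bar\partial^*$ with support near $0$. The norm on the left is the tangential Sobolev norm, and $\lesssim$ denotes an inequality up to a constant factor. The case $g=1$ is the subelliptic estimate of order $\varepsilon$.

\bigbreak Kohn [Ko79] generated multipliers by differentiation, determinants and roots. A differentiation halves the order, and an $R$-th root divides it by $R$. Using [DF78], he showed that $1$ is eventually reached when the boundary is real-analytic and of finite type. Examples of Heier [He08] and of Catlin and D'Angelo [CD10] show that the roots in his radicals cannot be bounded in terms of the type.

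\bigbreak Effective versions of the algorithm have been studied above all for the {\it special domains}, which are given by
$$
r={\rm Re}\,z_{n+1}+\sum_{j=1}^N|f_j|^2\leqno(1.1)
$$
with $f_j$ holomorphic and $f_j(0)=0$. For $f_j$ independent of $z_{n+1}$, effective termination is due to Siu [Si10, Si17] and to Kim and Zaitsev [KZ18, KZ21], who treated $q>1$ in [KZ22]. Siu [Si23] extended it, for $q=1$, to functions $f_j$ of all the variables. For type $\leq2T$ in $\C^3$, the order obtained in [KZ18] is
$$
2^{-T(T-1)-3}\,T^{-2}(T-1)^{-3}.
$$
In arbitrary dimension, with $m$ the codimension of the ideal of the $f_j$ in the ring of germs on $\C^n$, the order obtained in [KZ21] is
$$
\tfrac14\,(2n+2)^{-2(nm)^{(3n)^{n+1}}}.
$$
No formula is given in [Si23], but the procedure there differentiates each Weierstrass polynomial as many times as its degree, so that its loss is also exponential.

\bigbreak Plurisubharmonic weights [Ca87] provide another route to subelliptic estimates, and for triangular systems they give an order which is polynomial in the type [CC08]. For $q=1$ the order can never exceed the reciprocal of the type [Ca83]. It is thus natural to ask whether the exponential loss is inherent in Kohn's algorithm. We show that it is not, and we determine the number of rounds which the algorithm needs for special domains, up to a factor depending only on the dimension.

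\sect{\S2. Statement of Results and Topics in Their Argument.}

\para{2.1}{Kohn's Algorithm with Bounded Roots.} Fix integers $1\leq q\leq n$ and $R\geq1$. We define increasing ideals $\cI_k^R$ of smooth germs at $0$, starting from $\cI_0^R=(r)$. Let $\cA_k^R$ be generated by $\cI_k^R$ and the coefficients of all the forms
$$
\partial r\wedge\bar\partial r\wedge(\partial\bar\partial r)^{n+1-q-j}\wedge\partial g_1\wedge\cdots\wedge\partial g_j\leqno(2.1.1)
$$
with $0\leq j\leq n+1-q$ and $g_i\in\cI_k^R$. Let $\cI_{k+1}^R$ be generated by the germs $g$ such that $|g|^R\leq|h|$ for some $h\in\cA_k^R$. We call the passage from $k$ to $k+1$ a {\it round}.

By [Ko79, \S4], the function $r$ is a multiplier of order $1$, and the multipliers of a given order form an ideal. If the $g_i$ have order $\varepsilon\leq1$, the coefficients of (2.1.1) have order $\varepsilon/2$. If $h$ has order $\varepsilon$ and $|g|^R\leq|h|$, then $g$ has order $\varepsilon/R$. Consequently {\it every element of $\cI_k^R$ is a multiplier of order $(2R)^{-k}$}.

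Following D'Angelo [DA82], we say that the {\it $q$-type is $\leq p$} if there is a linear subspace $\Lambda$ of codimension $q-1$ such that $\ord(r\circ\gamma)\leq p\ord\gamma$ for all nonconstant holomorphic curves $\gamma:(\C,0)\to(\Lambda,0)$. Throughout, $p\geq2$ is an integer and
$$
C_n=2^{3^{n+3}}.
$$

\para{2.2}{Main Theorem.} Let $\Omega$ be the special domain (1.1), where $f_1,\cdots,f_N$ are holomorphic germs in $z_1,\cdots,z_{n+1}$ vanishing at $0$. If its $q$-type at $0$ is $\leq p$, then
$$
1\in\cI_k^2\quad\hbox{for some}\quad k\leq C_n\log_2p.
$$
In particular, Kohn's algorithm yields the subelliptic estimate for $(0,q)$-forms with $\varepsilon=p^{-2C_n}$.

\para{2.3}{Theorem (Optimality).} Let $q=1$, $n\geq2$ and $p=2\cdot3^b$ with $b\geq1$. For every $R$ there is a special domain in $\C^{n+1}$ of type $p$ such that
$$
1\notin\cI_k^R\quad\hbox{for}\quad k\leq(n-1)\log_3(p/2).
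$$

\medbreak Since $R$ may depend on $n$ and $p$, no effective version of the algorithm can avoid this many nested differentiations.

The Main Theorem is a case of the next result, which applies to the wider class of domains considered in [KZ21]. Call a holomorphic germ $\phi$ a {\it pre-multiplier} if, at all points near $0$ and for all $\xi\in\C^{n+1}$,
$$
|d\phi(\xi)|^2\lesssim\partial\bar\partial r(\xi,\bar\xi)+|\partial r(\xi)|^2.
$$

\para{2.4}{Theorem.} Let $\Omega$ be smooth and pseudoconvex near $0$. Suppose that $F:(\C^{n+1},0)\to(\C^{n+1},0)$ is a finite holomorphic map germ of degree $m$ whose first $n+2-q$ components are pre-multipliers. Then

\smallskip\noindent(a) $1\in\cI_k^2$ for some $k\leq n^{-1}C_n\log_2(2m)$;

\smallskip\noindent(b) $1\in\cI_m^{2n+2}$, so that the algorithm also yields $\varepsilon=(4n+4)^{-m}$.

\medbreak Part (b) is the better bound when $m$ is small. Its number of rounds is exactly optimal for $q=1$ and $m=n+1$, as we show in (8.2).

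\para{2.5}{Topics in the Argument.} The proof has five topics.

\medbreak\noindent(1) Estimation of the degree $m$ by the type (\S3).

\noindent(2) Construction of a transversal ideal by Wronskians (\S4).

\noindent(3) Acceleration of fiberwise differentiation by multiplier ideals (\S5).

\noindent(4) Termination for a finite collection of pre-multipliers (\S6).

\noindent(5) Passage from Jacobian determinants to Kohn's ideals (\S7).

\medbreak We start from Siu's method of differentiating a Weierstrass polynomial $P(t,y)$ in the fiber variable $t$, with pre-multipliers substituted for $y$ [Si10, Si23]. Instead of lowering the degree of $P$ by one at each step, we would like to halve it by taking an approximate square root. Multiplier ideals in the $L^2$ sense supply such roots, by the estimates which underlie [Sk77], [De92] and [DEL00]. Those estimates involve derivatives in all directions, whereas only $\partial_t$ is at our disposal. The second topic, which is the main new point, removes this discrepancy. Its use of Wronskians in one variable at a time is reminiscent of Roth's lemma [Ro55] and of the multiplicity operators of [BN15].

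\sect{\S3. Estimation of the Degree by the Type.}

\para{3.1}{Standard Facts.} We write $\cO$ for the ring of holomorphic germs at $0$ in the space under consideration, say $\C^D$. For an ideal $I$, we let $|I|$ be the sum of the absolute values of a finite set of generators, $\overline I$ the integral closure, $\ell(I)$ the codimension, and $\mult(I)$ the Hilbert--Samuel multiplicity. For the unit ideal the last two numbers are $0$. We use the following facts from [LT08], [HS06] and [Le60].

\medbreak\noindent(i) The following are equivalent: $g\in\overline I$; $|g|\lesssim|I|$; and $\ord(g\circ\gamma)\geq\ord(\gamma^*I)$ for all holomorphic curves $\gamma$ through $0$.

\medbreak\noindent(ii) Let $I$ be a proper ideal of finite codimension. Then $\mult(\overline I)=\mult(I)$ and $\mult(I^a)=a^D\mult(I)$. Moreover $D$ generic linear combinations of generators of $I$ generate an ideal of codimension $\mult(I)$, and
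$$
\ell(I)\leq\mult(I)\leq D!\,\ell(I).
$$
The last inequality is Lech's. Ideals of finite codimension in a ring of formal power series are generated by polynomials, so these facts apply to them as well.

\para{3.2}{Lemma.} Under the assumptions of the Main Theorem, there is a map $F$ as in Theorem (2.4) with $m\leq(p/2)^n$.

\pf We have
$$
\partial\bar\partial r(\xi,\bar\xi)=\sum_j|df_j(\xi)|^2,\qquad dz_{n+1}=2\partial r-2\sum_j\overline{f_j}\,df_j.
$$
Hence $z_{n+1}$ and all linear combinations of the $f_j$ are pre-multipliers. Let $\Lambda'=\Lambda\cap\{z_{n+1}=0\}$. Its dimension $n'$ satisfies $n+1-q\leq n'\leq n$. Let $I$ be the ideal generated by the $f_j$ on $\Lambda'$, and let ${\mathfrak m}$ be the maximal ideal there.

For curves $\gamma$ in $\Lambda'$ we have $2\ord(\gamma^*I)=\ord(r\circ\gamma)\leq p\ord\gamma$. Thus ${\mathfrak m}^p\subset\overline{I^2}$, and $\mult(I)\leq(p/2)^{n'}$. As the components of $F$ take $n'$ generic linear combinations of the $f_j$, then $z_{n+1}$, and then $n-n'$ linear forms which together with $z_{n+1}$ define $\Lambda'$. The degree of $F$ is $\mult(I)$, and its first $n'+1\geq n+2-q$ components are pre-multipliers. \hfill$\square$

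\medbreak Since $2m\leq p^n$, the Main Theorem follows from Theorem (2.4)(a).

\sect{\S4. Construction of a Transversal Ideal by Wronskians.} In this section and the next we work on $\C^{d+1}$, $d\geq1$, with coordinates $(t,y_1,\cdots,y_d)$ and standard basis $\be_0,\be_1,\cdots,\be_d$.

\para{4.1}{Terminology.} For an ideal $\fa\subset\cO$, let $\nu(\fa)$ be the vanishing order at $0$ of its restriction to the $t$-axis. Let $\fa^{[j]}$ be the ideal generated by the $\partial_t^ig$ with $g\in\fa$ and $0\leq i<j$. Thus $\fa^{[1]}=\fa$, and $\fa^{[j]}=\cO$ for $j>\nu(\fa)$.

Let $v$ denote the order of a formal Puiseux series in $s$ with complex coefficients. The exponents of each series have a common denominator. An {\it arc} $x$ is a $(d+1)$-tuple of such series of positive order. For rational $\alpha>0$ put
$$
v_x(\fa)=\min_{g\in\fa}v(g(x)),\qquad
u_\fa(x,\alpha)=\min_{g\in\fa,\ i\geq0}\big(v(\partial_t^ig(x))+i\alpha\big).
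$$
By Leibniz's rule it suffices to let $g$ run through a set of generators. The number $u_\fa(x,\alpha)$ measures the size of $\fa$ on the disk of radius $|s|^\alpha$ about $x$ in the $t$-direction. The definition gives
$$
\min\big(v_x(\fa^{[j]}),\,j\alpha\big)\leq u_\fa(x,\alpha)\leq v_x(\fa^{[j]})+(j-1)\alpha.\leqno(4.1.1)
$$
In particular $u_\fa(x,\alpha)\leq\nu(\fa)\alpha$. Expanding $g(x+Ts^\alpha\be_0)$ in powers of $s$, with polynomials in $T$ as coefficients, we also see that
$$
u_\fa(x,\alpha)=v_{x+\tau s^\alpha\be_0}(\fa)\quad\hbox{for all but finitely many }\tau\in\C.\leqno(4.1.2)
$$

We say that $\fa$ is {\it $C$-transversal in $y_1,\cdots,y_l$} if
$$
u_\fa(x,\alpha)\leq C\,u_\fa(x+\delta,\alpha)
$$
for all $x$, all $\alpha$, and all $\delta=\sum_{i=1}^l\delta_i\be_i$ with $v(\delta_i)\geq\alpha$. For example, $(y_1-t^m)$ is not $C$-transversal in $y_1$ for any $C<m$. The point of the next statement is that $C$ is independent of $m$.

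\para{4.2}{Proposition.} If $1\leq\nu(\fa)=m<\infty$, there is an ideal $\fb\subset\fa$ with $\nu(\fb)\leq m^{3^d}$ which is $C$-transversal in $y_1,\cdots,y_d$ with $C=16^{3^d-1}$.

\medbreak The proof needs two lemmas. The first rests on the observation that a $j$-fold root in $T$ which moves with $Y$ forces degree at least $j$ in $Y$.

\para{4.3}{Lemma.} Let $\Bbbk\subset\C$ be an algebraically closed subfield and $\tau\in\C\setminus\Bbbk$. Let $G(T,s,Y)\in\Bbbk[T][[s,Y]]$, and let $\eta$ be a Puiseux series over $\C$ of positive order. Put $v_i=v(\partial_T^iG(\tau,s,\eta))$. Then for all $i\geq0$ and $j\geq1$,
$$
v_i\geq\min\big(v_0,\cdots,v_{j-1},\,jv(\eta)\big).
$$

\pf We may assume $G\neq0$. Suppose first that all coefficients of $\eta$ lie in $\Bbbk$. Then $G(T,s,\eta)$ is either zero or has a leading coefficient in $\Bbbk[T]\setminus\{0\}$. Such a polynomial does not vanish at $\tau$. Hence $v_i\geq v_0$.

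Otherwise write $\eta=a+\zeta s^\beta+\cdots$, where $\zeta$ is the first coefficient outside $\Bbbk$ and $a$ is the sum of the preceding terms. Then $\beta\geq v(\eta)$. Expand
$$
G(T,s,a+s^\beta Z)=s^\mu G_0(T,Z)+\hbox{higher powers of }s,\qquad 0\neq G_0\in\Bbbk[T,Z].
$$
Each factor $Z$ comes with a factor $s^\beta$, so $\mu\geq\beta\deg_ZG_0$. Also $v_i\geq\mu$, with equality exactly when $\partial_T^iG_0(\tau,\zeta)\neq0$. If equality holds for some $i<j$, we are done.

If not, $\tau$ is a root of multiplicity $\geq j$ of $G_0(T,\zeta)$. Since $\zeta$ is transcendental over $\Bbbk$, this polynomial is nonzero. Let $Q\in\Bbbk[T,Z]$ be irreducible with $Q(\tau,\zeta)=0$. Up to a factor, $Q(T,\zeta)$ is the minimal polynomial of $\tau$ over $\Bbbk(\zeta)$, and it has simple roots. By Gauss's lemma $Q^j$ divides $G_0$. As $\tau$ is transcendental over $\Bbbk$, we have $\deg_ZQ\geq1$. Therefore $v_i\geq\mu\geq j\beta\geq jv(\eta)$. \hfill$\square$

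\bigbreak For an ideal $I$ of $S=\C[[s,Y]]$, let $v_\eta(I)$ be its order after the substitution $Y=\eta$.

\para{4.4}{Lemma.} Let $I,I_1,\cdots,I_a$ be ideals of finite codimension in $S$, and let $B$ be a positive integer. Suppose that $v_\eta(I)\leq B\max_iv_\eta(I_i)$ for every Puiseux series $\eta$ of positive order. Then $\ell(I)\leq2B^2\sum_i\ell(I_i)$.

\pf Put $J=\bigcap_iI_i$. Then $v_\eta(J^B)\geq v_\eta(I)$ for all $\eta$. Every curve not contained in $\{s=0\}$ is a reparametrization of some $Y=\eta(s)$. A curve in $\{s=0\}$ can be moved out of it by a term of high order, without changing the orders of $I$ and $J$. So $J^B\subset\overline I$ by (3.1)(i). By (3.1)(ii),
$$
\ell(I)\leq\mult(I)\leq B^2\mult(J)\leq2B^2\ell(J)\leq2B^2\sum_i\ell(I_i).\eqno\square
$$

\para{4.5}{Wronskian Ideals.} Fix $l$. For an ideal $\fc\subset\cO$, let $W_j(\fc)$ be generated by the Wronskians
$$
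\det\big(\partial_{y_l}^bg_a\big)_{0\leq a,b<j},\qquad g_0,\cdots,g_{j-1}\in\fc.
$$
The Wronskian of $g,y_lg,\cdots,y_l^{j-1}g$ is a nonzero constant times $g^j$. Hence $\nu(W_j(\fc))\leq j\nu(\fc)$.

Let $X$ be an arc with entries in $\C[[s]]$, and let $\fc(X+Y\be_l)$ be the ideal of $S$ generated by the $g(X+Y\be_l)$ with $g\in\fc$. Then
$$
v_X(W_j(\fc))=\ell\big(\fc(X+Y\be_l)+(Y^j)\big).\leqno(4.5.1)
$$
Indeed, $S/(Y^j)$ is a free $\C[[s]]$-module of rank $j$. The $\C[[s]]$-span of the classes of the $g(X+Y\be_l)$ is stable under multiplication by $Y$, because $y_l\fc\subset\fc$. It is therefore the image of $\fc(X+Y\be_l)$. Its codimension is the least order of the $j\times j$ minors of the matrix of coefficients. Up to nonzero constants, these minors are the Wronskians evaluated at $X$.

\para{4.6}{Proof of Proposition (4.2).} Every ideal is $1$-transversal in the empty set of variables. Assume that $\nu(\fa)=m$ and that $\fa$ is $C$-transversal in $y_1,\cdots,y_{l-1}$ for a positive integer $C$. In this proof $j$ and $j'$ run through $1,2,4,8,\cdots$. Put
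$$
\fb=\prod_jW_j\big(\fa^{[j]}\big)^j.
$$
The factors with $j>m$ are the unit ideal. We show that $\fb\subset\fa$, that $\nu(\fb)\leq m^3$, and that $\fb$ is $256C^3$-transversal in $y_1,\cdots,y_l$. Since $16\cdot256C^3=(16C)^3$, applying this for $l=1,\cdots,d$ proves the proposition.

The factor with $j=1$ is $\fa$, so $\fb\subset\fa$. Next,
$$
\nu(\fb)\leq\sum_{j\leq m}j^2(m-j+1)\leq\tfrac14(m+1)^2(2m-1)\leq m^3.
$$

For the transversality, fix $x$, $\alpha$ and $\delta=\delta'+\delta_l\be_l$ as in (4.1), with $\delta'=\sum_{i<l}\delta_i\be_i$. After replacing $s$ by a power of $s$, we may assume that $\alpha$ is an integer and that $x$ and $\delta$ have entries in $\C[[s]]$. Let $\Bbbk\subset\C$ be a countable algebraically closed field containing the coefficients of $x$ and the Taylor coefficients of a finite set of generators of $\fa$. Choose $\tau\notin\Bbbk$ such that (4.1.2) holds for $\fb$ at both $x$ and $x+\delta$. Put $X=x+\tau s^\alpha\be_0$ and
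$$
I_j=\fa^{[j]}(X+Y\be_l)+(Y^j),\qquad I_j'=\fa^{[j]}(X+\delta'+Y\be_l)+\big((Y-\delta_l)^j\big).
$$
By (4.5.1), together with the translation $Y\mapsto Y+\delta_l$ in the second case,
$$
u_\fb(x,\alpha)=\sum_jj\,\ell(I_j),\qquad u_\fb(x+\delta,\alpha)=\sum_jj\,\ell(I_j').\leqno(4.6.1)
$$
In particular all these ideals have finite codimension. We claim that for every $j$ and $\eta$,
$$
v_\eta(I_j)\leq4C\max_{j'\geq j/(4C)}v_\eta(I'_{j'}).\leqno(4.6.2)
$$

To prove this, let $z=X+\eta\be_l$ and
$$
\theta=v_\eta(I_j)=\min\big(v_z(\fa^{[j]}),\,jv(\eta)\big).
$$
We may assume $\theta>0$. Put $\beta=\min(\alpha,\theta/j)$. We first check that
$$
u_\fa(z,\beta)\geq\theta.
$$
If $\beta=\theta/j$, this is the first inequality of (4.1.1). If $\beta=\alpha$, apply Lemma (4.3) to $G=g(x+Ts^\alpha\be_0+Y\be_l)$ for each of the chosen generators $g$ of $\fa$. Here $v_i=v(\partial_t^ig(z))+i\alpha$, which is $\geq\theta$ for $i<j$. As $jv(\eta)\geq\theta$, the lemma gives $v_i\geq\theta$ for all $i$, as required.

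Since $\beta\leq\alpha$, the transversality of $\fa$ now gives $u_\fa(z+\delta',\beta)\geq\theta/C$. Let $j'$ be the smallest of $1,2,4,\cdots$ with $j'\beta\geq\theta/(4C)$. Then $j'\geq j/(4C)$ and $(j'-1)\beta\leq\theta/(2C)$. By the second inequality of (4.1.1),
$$
v_{z+\delta'}(\fa^{[j']})\geq\frac\theta C-(j'-1)\beta\geq\frac\theta{2C}.
$$
Moreover $v(\eta-\delta_l)\geq\min(\theta/j,\alpha)=\beta$, so $j'v(\eta-\delta_l)\geq\theta/(4C)$. Thus $v_\eta(I'_{j'})\geq\theta/(4C)$, which proves (4.6.2).

Lemma (4.4) gives $\ell(I_j)\leq32C^2\sum_{j'\geq j/(4C)}\ell(I'_{j'})$. The sum of the powers of two $j\leq4Cj'$ is at most $8Cj'$. Hence
$$
\sum_jj\,\ell(I_j)\leq256C^3\sum_{j'}j'\,\ell(I'_{j'}).
$$
By (4.6.1) this is the asserted transversality. \hfill$\square$

\sect{\S5. Acceleration of Fiberwise Differentiation by Multiplier Ideals.} Starting from an ideal $\fa_0=\fa$, define increasing ideals by
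$$
\fa_{l+1}=\big\{g\in\cO:\ |g|^2\lesssim|\fa_l^{[2]}|\big\}.\leqno(5.0)
$$
Each step consists of one differentiation in $t$ and one square root.

\para{5.1}{Proposition.} If $1\leq\nu(\fa)=m<\infty$, then $\fa_L=\cO$, where $L$ is the integer part of $(d+1)\,3^d\,16^{3^d}\log_2(2m)$.

\medbreak Let $\fb$ and $C$ be as in Proposition (4.2). For rational $c>0$, let $\cJ_c$ be the ideal of germs $g$ such that $|g|^2|\fb|^{-2c}$ is integrable near $0$. We show that a bounded number of steps leads from $\cJ_c$ to $\cJ_{c/2}$.

\para{5.2}{Three Inequalities.} The analogue of $u_\fb$ for balls is
$$
w(x,\alpha)=\min_{g\in\fb,\ \rho\in{\mathbb N}^{d+1}}\big(v(\partial^\rho g(x))+|\rho|\alpha\big).
$$
As in (4.1.2), it equals $u_\fb(x+\delta,\alpha)$ for $\delta=s^\alpha\sum_{i=1}^d\xi_i\be_i$ with generic $\xi_i\in\C$. Transversality therefore gives
$$
u_\fb(x,\alpha)\leq C\,w(x,\alpha).\leqno(5.2.1)
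$$

Next let $x$ be a convergent arc. For small $s>0$, let $B_s$ be the ball of radius $s^\alpha$ about $x(s)$. By Taylor's formula $|\fb|\lesssim s^{w(x,\alpha)}$ on $B_s$. For $g\in\cJ_c$ the mean value inequality yields
$$
|g(x(s))|^2\lesssim s^{-2(d+1)\alpha}\int_{B_s}|g|^2\lesssim s^{2cw(x,\alpha)-2(d+1)\alpha}.
$$
Hence, for convergent arcs,
$$
v_x(\cJ_c)\geq c\,w(x,\alpha)-(d+1)\alpha.\leqno(5.2.2)
$$

Finally we use the subadditivity theorem of Demailly, Ein and Lazarsfeld [DEL00], which states that $\cJ_{c+c'}\subset\cJ_c\cJ_{c'}$. For $c=a/b$ it gives $\fb^a\subset\cJ_a\subset\cJ_c^b$. By (4.1.2),
$$
u_{\cJ_c}(x,\alpha)\leq c\,u_\fb(x,\alpha),\qquad\nu(\cJ_c)\leq c\,\nu(\fb).\leqno(5.2.3)
$$

\para{5.3}{Proof of Proposition (5.1).} Put $\kappa=4(d+1)C$. Let $x$ be a convergent arc, let $0<\theta\leq v_x(\cJ_c^{[\kappa]})$ be rational, and take $\alpha=\theta/\kappa$. By (4.1.1), (5.2.3) and (5.2.1),
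$$
\theta\leq u_{\cJ_c}(x,\alpha)\leq c\,u_\fb(x,\alpha)\leq cC\,w(x,\alpha).
$$
Applying (5.2.2) with $c/2$ in place of $c$, we obtain
$$
v_x(\cJ_{c/2})\geq\frac\theta{2C}-\frac{(d+1)\theta}\kappa=\frac\theta{4C}.
$$
By (3.1)(i) this means that
$$
|\cJ_{c/2}|^{4C}\lesssim|\cJ_c^{[\kappa]}|.
$$
If $\cJ_c\subset\fa_l$, then $\cJ_c^{[\kappa]}\subset\fa_{l+\kappa-1}$. The number $4C$ is a power of two, so $\log_2(4C)\leq\kappa$ further steps extract the required root. Thus
$$
\cJ_c\subset\fa_l\quad\hbox{implies}\quad\cJ_{c/2}\subset\fa_{l+2\kappa}.
$$

To start the process, observe that $w(x,\alpha)\geq\alpha$ whenever $\alpha\leq v_x(\fb)$. So (5.2.2) gives $v_x(\cJ_{d+2})\geq v_x(\fb)\geq v_x(\fa)$, and $\cJ_{d+2}\subset\fa_1$.

By (5.2.3), $\cJ_c=\cO$ as soon as $c\,m^{3^d}<1$. Starting from $c=d+2$, this happens after at most
$$
1+\log_2(d+2)+3^d\log_2m\leq3^d\log_2(2m)
$$
halvings. The total number of steps is at most $1+2\kappa\,3^d\log_2(2m)$. Since $2\kappa=\frac12(d+1)16^{3^d}$, this is within the stated bound. \hfill$\square$

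\sect{\S6. Termination for a Finite Collection of Pre-Multipliers.} Let $F=(F_1,\cdots,F_d):(\C^d,0)\to(\C^d,0)$ be a finite map germ of degree $m$, with $d\geq2$. For an ideal $M$ of holomorphic germs in $z_1,\cdots,z_d$, let $\Jac(M)$ be generated by $M$ and the Jacobian determinants of all $d$-tuples from $M\cup\{F_1,\cdots,F_d\}$. By multilinearity, $\Jac(M)$ contains the determinant of any $d$ forms in the $\cO$-module spanned by the $dF_i$ and the $dg$ with $g\in M$.

\para{6.1}{Proposition.} (a) With $L$ as in (5.1), there are ideals $M_0=0,M_1,\cdots,M_{dL}=\cO$ such that $|M_{\sigma+1}|^{2d}\lesssim|\Jac(M_\sigma)|$.

\smallskip\noindent(b) There are ideals $E_0=0,E_1,\cdots,E_m=\cO$ such that $E_{j+1}$ is generated by germs whose $d$-th powers lie in $\Jac(E_j)$.

\medbreak For a linear form $\lambda$ on $\C^d$, consider
$$
P^\lambda(t,y)=\prod_{z\in F^{-1}(y)}(t-\lambda(z)),
$$
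where the fiber is counted with multiplicities. This is a Weierstrass polynomial of degree $m$ in $t$. It depends polynomially on $\lambda$, and $P^\lambda(\lambda(z),F(z))=0$.

\para{6.2}{Proof of (a).} For $1\leq i\leq d$, let $\fa_{i,l}$ be the chain (5.0) which starts from the principal ideal $(P^{z_i})$. For $h\in\fa_{i,l}$ write $\tilde h(z)=h(z_i,F(z))$, and let $A_{i,l}$ be the ideal generated by these germs. Then $A_{i,0}=0$, and $A_{i,L}=\cO$ by Proposition (5.1). Put
$$
M_\sigma=\sum_{\substack{l_1+\cdots+l_d=\sigma\\ 0\leq l_i\leq L}}A_{1,l_1}\cdots A_{d,l_d}.
$$

Fix a holomorphic curve through $0$, and write $v$ for the order along it. Let $\mu=v(M_{\sigma+1})$ and $\theta=v(\Jac(M_\sigma))$. By (3.1)(i) we must show that $\theta\leq2d\mu$. We may assume that $\mu<\infty$ and $\theta>3\mu$.

Choose $l_i$ with $\sum l_i=\sigma+1$ and $h_i\in\fa_{i,l_i}$ such that $U_i=\tilde h_i$ satisfy $\sum_iv(U_i)=\mu$. All $l_i$ are positive, since $A_{i,0}=0$. Put $V_i=\prod_{j\neq i}U_j$. For every $g\in\fa_{i,l_i-1}$ we have $\tilde gV_i\in M_\sigma$, and therefore
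$$
v(\tilde g)\geq\theta-\mu>2\mu\geq2v(U_i).
$$
On the other hand $|h_i|^2\lesssim|\fa_{i,l_i-1}^{[2]}|$. So there must be some $g_i\in\fa_{i,l_i-1}$ such that $g_i'(z)=(\partial_tg_i)(z_i,F(z))$ has order $\leq2v(U_i)$. Modulo $dF_1,\cdots,dF_d$,
$$
d(\tilde g_iV_i)\equiv g_i'V_i\,dz_i+\tilde g_i\,dV_i,\qquad v(g_i'V_i)\leq2\mu<v(\tilde g_i).
$$
The determinant of the $d$ forms on the right side of the congruence lies in $\Jac(M_\sigma)$. In each of these forms the first term has strictly lower order than the second. The determinant thus has order $\sum_iv(g_i'V_i)\leq2d\mu$. Hence $\theta\leq2d\mu$. \hfill$\square$

\para{6.3}{Proof of (b).} Put $Q_j^\lambda(z)=(\partial_t^jP^\lambda)(\lambda(z),F(z))$, and let $E_j$ be generated by the $Q_j^\lambda$ for all $\lambda$. Then $E_0=0$ and $E_m=\cO$. Modulo the $dF_i$ we have $dQ_j^\lambda\equiv Q_{j+1}^\lambda\,d\lambda$. Consequently
$$
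Q_{j+1}^{\lambda_1}\cdots Q_{j+1}^{\lambda_d}\in\Jac(E_j)
$$
for linearly independent $\lambda_1,\cdots,\lambda_d$. This product is a polynomial map from the $\lambda_i$ to a finite-dimensional space of germs. By continuity it lies in $\Jac(E_j)$ for all choices of the $\lambda_i$. In particular $(Q_{j+1}^\lambda)^d\in\Jac(E_j)$. \hfill$\square$

\sect{\S7. Passage from Jacobian Determinants to Kohn's Ideals.} We return to the setting of Theorem (2.4), with $d=n+1$.

\para{7.1}{Lemma.} Let $M$ be an ideal of holomorphic germs contained in $\cI_k^R$. Then $|\Jac(M)|^2\leq h$ for some nonnegative $h\in\cA_k^R$.

\pf It suffices to treat each generator. For $g\in M$ we have $|g|^2=\bar gg\in\cA_k^R$. Consider a nonzero Jacobian determinant $\Delta$ of $d$ functions from $M\cup\{F_1,\cdots,F_d\}$. Among these functions there are $d-q+1$, say $\phi_1,\cdots,\phi_{d-q+1}$, which are pre-multipliers or elements of $M$. Let $g_1,\cdots,g_j$ be those in $M$, and regard
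$$
H=\partial\bar\partial r+\partial r\wedge\bar\partial r+\sum_{i=1}^jdg_i\wedge\overline{dg_i}
$$
as a Hermitian form. It is nonnegative, and $\sum_i|d\phi_i(\xi)|^2\lesssim H(\xi,\bar\xi)$.

Let $\lambda_1\geq\cdots\geq\lambda_d$ be the eigenvalues of $H$, and let $\mu_1\geq\cdots\geq\mu_{d-1}$ be those of its restriction to $\ker\partial r$. By the minimax principle $\lambda_{i+1}\leq\mu_i$ and
$$
|\Delta|^2\lesssim|d\phi_1\wedge\cdots\wedge d\phi_{d-q+1}|^2\lesssim\lambda_1\cdots\lambda_{d-q+1}\lesssim\mu_1\cdots\mu_{d-q}.
$$
The last product is at most the elementary symmetric function of degree $d-q$ in the $\mu_i$. That function, multiplied by $|\partial r|^2$, is a nonzero constant times the coefficient of
$$
\partial r\wedge\bar\partial r\wedge H^{d-q}\wedge\Big(\sum_idz_i\wedge d\bar z_i\Big)^{q-1}.
$$
When $H^{d-q}$ is expanded, every nonzero term contains a factor of the form (2.1.1). So this coefficient belongs to $\cA_k^R$. \hfill$\square$

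\para{7.2}{Proof of Theorem (2.4).} Suppose that $M_\sigma\subset\cI_k^2$. By Proposition (6.1)(a) and Lemma (7.1), every $g\in M_{\sigma+1}$ satisfies $|g|^{4d}\leq h$ for some $h\in\cA_k^2$. As $4d\leq2^{d+1}$, we get $g^{2^d}\in\cI_{k+1}^2$. After $d$ more square roots we have $g\in\cI_{k+d+1}^2$. It follows that $1\in\cI_k^2$ with
$$
k=(d+1)dL\leq d(d+1)^2\,3^d\,16^{3^d}\log_2(2m).
$$
Since $(d-1)d(d+1)^23^d\leq32^{3^d}$ and $C_n=512^{3^d}$, this proves (a).

In the same way, Proposition (6.1)(b) and Lemma (7.1) give $E_j\subset\cI_j^{2d}$ by induction on $j$. This proves (b). By Lemma (3.2) the proof of the Main Theorem is also complete. \hfill$\square$

\sect{\S8. Examples for Optimality.} In this section $q=1$. The forms (2.1.1) then have bidegree $(n+1,\ast)$, so their size is that of their contraction with any one $\partial/\partial z_i$. For a special domain, the contraction of $\partial\bar\partial r$ with $\partial/\partial z_i$ is $\sum_j(\partial_{z_i}f_j)\overline{df_j}$. Hence, for each $i$, the coefficients of (2.1.1) are
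$$
\lesssim|\partial_{z_i}r|+\sum_{a=1}^N|\partial_{z_i}f_a|+\sum_{a=1}^j|\partial_{z_i}g_a|.\leqno(8.0)
$$

\para{8.1}{Proof of Theorem (2.3).} As in [He08] and [CD10], we use terms of high order which do not affect the type, but we use many scales at once. Put $D=(n-1)b$ and $K=2R$. Choose a map $a\mapsto i(a)$ from $\{1,\cdots,D\}$ to $\{1,\cdots,n-1\}$ which takes every value $b$ times. Let $f_n=z_n$, and for $i<n$ let
$$
f_i=\prod\Big(z_i-\sum_{a:\,i(a)=i}\epsilon_az_n^{K^a}\Big).
$$
The product runs over the $3^b$ choices of $\epsilon_a\in\{0,1,\sqrt{-1}\}$ for the indices $a$ with $i(a)=i$. These functions generate the ideal $(z_1^{3^b},\cdots,z_{n-1}^{3^b},z_n)$, so the special domain (1.1) has type $2\cdot3^b$.

For $\epsilon\in\{0,1,\sqrt{-1}\}^D$ and small $s>0$, let $x_\epsilon(s)$ be the point with coordinates
$$
z_i=\sum_{a:\,i(a)=i}\epsilon_as^{K^a}\quad(i<n),\qquad z_n=s,\qquad z_{n+1}=-s^2.
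$$
The function $r$ vanishes at all these points, and the values of the $f_j$ do not depend on $\epsilon$. We claim that for $0\leq k\leq D$,
$$
g(x_\epsilon(s))=O\big(s^{2K^{D-k}}\big)\quad\hbox{for all }g\in\cI_k^R\hbox{ and all }\epsilon.
$$

This is clear for $k=0$. Assume it for some $k<D$, and put $a=D-k$, $i=i(a)$ and $\delta=s^{K^a}$. As $\epsilon_a$ varies, $x_\epsilon(s)$ runs through the vertices of the triangle $\{0,\delta,\sqrt{-1}\,\delta\}$, translated, in the $z_i$-direction. If the values of a smooth function at these vertices differ by $O(\delta^2)$, Taylor's formula shows that its $z_i$-derivative is $O(\delta)$ there. This applies to $r$, to the $f_j$, and to every element of $\cI_k^R$.

By (8.0), all elements of $\cA_k^R$ are $O(\delta)$ at the points $x_\epsilon(s)$. Those of $\cI_{k+1}^R$ are then $O(\delta^{1/R})=O(s^{2K^{a-1}})$. This proves the claim. In particular $1\notin\cI_D^R$, and $D=(n-1)\log_3(p/2)$. \hfill$\square$

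\para{8.2}{Sharpness of Theorem (2.4)(b).} Let $m=n+1$, and take the Morin map
$$
f_1=z_1^m+\sum_{j=2}^{m-1}z_jz_1^{m-j},\qquad f_j=z_j\quad(2\leq j\leq n).
$$
Then $(f_1,\cdots,f_n,z_{n+1})$ has degree $m$. Put
$$
Z_k=\{r=0,\ \partial_{z_1}f_1=\cdots=\partial_{z_1}^kf_1=0\}.
$$
For $k\leq m-2$ this is a real submanifold near $0$, because $\partial_{z_1}^if_1$ has linear part $i!\,z_{m-i}$ for $1\leq i\leq m-2$. At a point of $Z_{k+1}$ the complex $z_1$-direction is tangent to $Z_k$, and $\partial_{z_1}r$ and all $\partial_{z_1}f_j$ vanish. By (8.0) and induction, $\cI_k^R$ vanishes on $Z_k$ for $k\leq m-1$. Since $0\in Z_{m-1}$, we have $1\notin\cI_{m-1}^R$ for every $R$.

Thus $m$ rounds are needed. In particular the factor in front of $\log_2(2m)$ in Theorem (2.4)(a) cannot be independent of $n$.

\sect{\S9. Remarks on the Scope of the Result.} The theorem of Brian\c con and Skoda [BS74] states that $(\overline I)^d\subset I$ for ideals of holomorphic germs on $\C^d$. In Proposition (6.1)(a) it gives $g^{2d^2}\in\Jac(M_\sigma)$ for all $g\in M_{\sigma+1}$. The logarithmic bound therefore also holds for the purely holomorphic algorithm of Jacobian determinants, ideals and roots used in [Si10], [KZ21] and [Si23], with roots of order at most $2d^2$.

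\bigbreak Theorems (2.2) and (2.3) settle the growth in $p$, but not the growth in $n$. Our constant $C_n$ is doubly exponential, while the lower bound is linear in $n$. We do not claim that $p^{-2C_n}$ is the best order in the subelliptic estimate itself. Our argument also needs a finite map of pre-multipliers, and it does not decide whether $O_n(\log p)$ rounds suffice for every real-analytic or smooth pseudoconvex domain of type $p$.

\bigbreak\noindent{\bf References}

\rf{BN15} G. Binyamini and D. Novikov, Multiplicity operators. arXiv:1309.1868.

\rf{BS74} J. Brian\c con and H. Skoda, Sur la cl\^oture int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point de $\C^n$. {\it C. R. Acad. Sci. Paris S\'er. A} {\bf 278} (1974), 949--951.

\rf{Ca83} D. Catlin, Necessary conditions for subellipticity of the $\bar\partial$-Neumann problem. {\it Ann. of Math.} {\bf 117} (1983), 147--171.

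\rf{Ca87} D. Catlin, Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains. {\it Ann. of Math.} {\bf 126} (1987), 131--191.

\rf{CC08} D. Catlin and J.-S. Cho, Sharp estimates for the $\bar\partial$-Neumann problem on regular coordinate domains. arXiv:0811.0830.

\rf{CD10} D. Catlin and J. P. D'Angelo, Subelliptic estimates. In {\it Complex Analysis}, Trends Math., Birkh\"auser, Basel, 2010, 75--94.

\rf{DA82} J. P. D'Angelo, Real hypersurfaces, orders of contact, and applications. {\it Ann. of Math.} {\bf 115} (1982), 615--637.

\rf{De92} J.-P. Demailly, Regularization of closed positive currents and intersection theory. {\it J. Algebraic Geom.} {\bf 1} (1992), 361--409.

\rf{DEL00} J.-P. Demailly, L. Ein and R. Lazarsfeld, A subadditivity property of multiplier ideals. {\it Michigan Math. J.} {\bf 48} (2000), 137--156.

\rf{DF78} K. Diederich and J. E. Fornaess, Pseudoconvex domains with real-analytic boundary. {\it Ann. of Math.} {\bf 107} (1978), 371--384.

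\rf{He08} G. Heier, Finite type and the effective Nullstellensatz. {\it Comm. Algebra} {\bf 36} (2008), 2947--2957. (The example is in \S1.1 of the preprint version.)

\rf{HS06} C. Huneke and I. Swanson, {\it Integral Closure of Ideals, Rings, and Modules}. Cambridge University Press, 2006.

\rf{KZ18} S.-Y. Kim and D. Zaitsev, Jet vanishing orders and effectivity of Kohn's algorithm in dimension 3. {\it Asian J. Math.} {\bf 22} (2018), 545--568.

\rf{KZ21} S.-Y. Kim and D. Zaitsev, Triangular resolutions and effectiveness for holomorphic subelliptic multipliers. {\it Adv. Math.} {\bf 387} (2021); arXiv:2003.06482.

\rf{KZ22} S.-Y. Kim and D. Zaitsev, $q$-effectiveness for holomorphic subelliptic multipliers. arXiv:2112.14974.

\rf{Ko79} J. J. Kohn, Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions. {\it Acta Math.} {\bf 142} (1979), 79--122.

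\rf{Le60} C. Lech, Note on multiplicities of ideals. {\it Ark. Mat.} {\bf 4} (1960), 63--86.

\rf{LT08} M. Lejeune-Jalabert and B. Teissier, Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e. {\it Ann. Fac. Sci. Toulouse Math.} {\bf 17} (2008), 781--859.

\rf{Ro55} K. F. Roth, Rational approximations to algebraic numbers. {\it Mathematika} {\bf 2} (1955), 1--20.

\rf{Si10} Y.-T. Siu, Effective termination of Kohn's algorithm for subelliptic multipliers. {\it Pure Appl. Math. Q.} {\bf 6} (2010), 1169--1241.

\rf{Si17} Y.-T. Siu, New procedure to generate multipliers in complex Neumann problem and effective Kohn algorithm. arXiv:1703.06257.

\rf{Si23} Y.-T. Siu, Effective Kohn algorithm for special domain defined by functions depending on all variables. arXiv:2306.16494.

\rf{Sk77} H. Skoda, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ et applications arithm\'etiques. In {\it S\'eminaire P. Lelong 1975/76}, Lecture Notes in Math. {\bf 578}, Springer, 1977, 314--323.

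\end{document}
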